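\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\newcommand{\ab}{\lvert\cdot\rvert}
\newcommand{\into}{\hookrightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Cuspidal Types of Global Arthur Parameters]{On Cuspidal Types of Global Arthur Parameters for Symplectic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70, 22E55; Secondary 22E50}
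\keywords{Arthur Packets, Cuspidal Spectrum, Totally Imaginary Fields}

\begin{abstract}
Over a totally imaginary number field, Jiang and Liu gave sufficient conditions for a global Arthur packet of $\Sp_{2n}$ to have no cuspidal member. Their conditions depend only on the type of the parameter $\boxplus_i(\tau_i,b_i)$, that is, on the degrees $a_i$ of the $\tau_i$ and on the integers $b_i$. We determine exactly which types occur in the cuspidal spectrum. The answer is one inequality for each summand, and it is the same for all totally imaginary fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with ring of adeles $\BA$. According to Arthur (\cite{Ar13}), each irreducible representation in the discrete spectrum of $\Sp_{2n}(\BA)$ lies in the global packet $\Pi_\psi$ of a unique parameter
\begin{equation}\label{ap}
\psi=(\tau_1,b_1)\boxplus\cdots\boxplus(\tau_r,b_r).
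\end{equation}
Here $\tau_i$ is a self-dual cuspidal representation of $\GL_{a_i}(\BA)$, orthogonal if $b_i$ is odd and symplectic if $b_i$ is even. The summands are distinct, and $\prod_i\omega_{\tau_i}^{b_i}=1$. We call $(\ul a,\ul b)=((a_i),(b_i))$ the {\sl type} of $\psi$. In general, a type is a pair of $r$-tuples of positive integers such that $a_i$ is even whenever $b_i$ is, and $\sum_ia_ib_i=2n+1$ with $n\geq1$. A type is {\sl cuspidal} if some packet of that type has a cuspidal member.

In \cite{JL16}, D. Jiang and B. Liu ask which packets have no cuspidal members. Their main results (Theorems 4.1--4.4) concern totally imaginary $F$. They say that a type is not cuspidal once $2n$ exceeds one of three bounds
$$N_{\ul a}\geq N^{(1)}_{\ul a,\ul b}\geq N^{(2)}_{\ul a,\ul b},\qquad N_{\ul a}=\Big(\sum_ia_i\Big)^2-1.$$
The proofs use Fourier coefficients. The last bound, which they expected to be sharp, assumes Jiang's conjectural upper bound for wave-front sets. For progress on the local form of that conjecture we refer to \cite{MR17}, \cite{AC26} and \cite{AIMV26}. Earlier, S. Kudla and S. Rallis (\cite{KR94}) had bounded $b_i$ for $a_i=1$ over every number field.

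The other closely related work is that of C. M\oe glin (\cite{M08}, \cite{M11}). She conjectures a description of the non-cuspidal members of a given packet, by local conditions and the non-vanishing of central $L$-values, and treats representations with cohomology at infinity. Both of her obstructions appear below.

The objective of this paper is to find all cuspidal types. In Definition \ref{reach} we attach to each $i$ an even integer $R_i\geq0$. It is computed, by a finite and elementary procedure, from the pairs $(a_j,b_j)$ with $b_j<b_i$. Our main result (Theorem \ref{main}) is that, for every totally imaginary $F$,
$$
(\ul a,\ul b)\text{ is cuspidal}\quad\Longleftrightarrow\quad b_i\leq a_i+R_i\ \text{ for all } i.
$$
Let $a_i^*$ be the largest integer $\leq a_i$ with the parity of $b_i$. It follows (Corollary \ref{gap}) that a cuspidal type satisfies, for every $i$,
\begin{equation}\label{gapcond}
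b_i\leq a_i,\qquad\text{or}\qquad 0<b_i-b_j\leq a_i^*+a_j^*\ \text{ for some } j.
\end{equation}
This condition is also sufficient when $a_j\leq b_j+1$ for all $j$, for instance when all $a_j\leq2$. For general types, the computation of $R_i$ contains a packing problem. The theorem excludes infinitely many types with $2n=N^{(2)}_{\ul a,\ul b}$, so the expectation of \cite{JL16} does not hold. No criterion depending only on the type can exclude more. We do not decide which individual parameters of a cuspidal type have cuspidal members, and we do not treat fields with real places.

For necessity, we show that the Eisenstein series induced from $\tau_i\ab^s\otimes\pi$, with $\pi$ cuspidal, has no pole at $s=\frac{b_i-1}2$, although its normalizing factor usually has one. Playing such poles against what is known of the residual spectrum is a familiar idea (\cite{K99}, \cite{M08}). The main work is to find the types for which a local factor can cancel the pole. We do this with a combinatorial model for the $p$-adic packets of M\oe glin, B. Xu and H. Atobe. For sufficiency, we construct $\tau_i$ with prescribed local components and root numbers.

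Section 2 recalls the facts on Arthur packets that we use. As in \cite{JL16}, the results of \cite{Ar13} are taken as known. Section 3 contains the combinatorics, and Section 4 its local consequences. The main theorem is proved in Section 5, which ends with examples.

\section{Global and Local Arthur Packets}

\subsection{The discrete spectrum}
Let $S_d$ be the irreducible representation of $\SL_2(\BC)$ of dimension $d$. A local $L$-parameter $\phi$ is a sum of representations $\rho\ab^y\otimes S_x$, with $\rho$ irreducible and bounded and $y$ real; here $x=1$ at archimedean places. We call the $y$ its {\sl exponents} and put $\|\phi\|^2=\sum y^2x\dim\rho$. The $L$-parameter of $\pi$ is written $\phi_\pi$. We identify $\tau_{i,v}$ with its $L$-parameter, whose exponents satisfy $|y|<\frac12$. Then $\psi_v=\oplus_i\tau_{i,v}\otimes S_{b_i}$, and $\phi_{\psi_v}$ is the associated $L$-parameter.

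Let $\alpha_k$ act by $-1$ on the $k$-th summand of $\psi$ and by $1$ on the others. Each $\pi_v\in\Pi_{\psi_v}$ gives signs $\langle\alpha_k,\pi_v\rangle$, whose product over $k$ is $1$. By \cite[Theorem 1.5.2]{Ar13}, $\otimes_v\pi_v\in\Pi_\psi$ occurs in the discrete spectrum if and only if
\begin{equation}\label{mf}
\prod_v\langle\alpha_k,\pi_v\rangle=\prod_{l:\ b_l\not\equiv b_k\ (2)}\varepsilon_{kl}^{\min(b_k,b_l)}\quad\text{for all }k,
\qquad \varepsilon_{kl}=\varepsilon(\tfrac12,\tau_k\times\tau_l).
\end{equation}
The member of the $L$-packet of $\phi_{\psi_v}$ with trivial character lies in $\Pi_{\psi_v}$, and all its signs are $1$ (\cite[Proposition 7.4.1]{Ar13}). We call it the {\sl base point}.

\subsection{Finite places}\label{finite}
Write a local parameter as $\psi_1\oplus\psi_0\oplus\psi_1^\vee$, where $\psi_0$ is the sum of its irreducible orthogonal summands. Its packet is multiplicity free (\cite{M11b}). The members are irreducibly induced from the $\pi_0\in\Pi_{\psi_0}$, and have $L$-parameters $\phi_{\psi_1}\oplus\phi_{\pi_0}\oplus\phi_{\psi_1}^\vee$ (\cite[Section 5.1]{M11}). So assume that $\psi=\psi_0$, the case of {\sl good parity}. The summands $\rho\otimes S_x\otimes S_t$ with a given $\rho$ form the {\sl line} $\rho$. They satisfy $x+t\equiv\kappa\pmod 2$, where $\kappa=0$ if $\rho$ is orthogonal and $\kappa=1$ if $\rho$ is symplectic.

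We call $x$ the {\sl position} and $t$ the {\sl time} of a point $z=(x,t)$. For $z'=(x',t')$, write
$$z\leq z'\ \text{ if }\ t'-t\geq|x'-x|,\qquad z\prec z'\ \text{ if }\ t'-t>|x'-x|,$$
and put $d(z,z')=\max(|x-x'|,|t-t'|)$. ``Incomparable'' always refers to $\prec$.

A {\sl word} is a sequence of points $P_k=(x_k,t_k)$ with $x_k\geq1$ and $x_k+t_k\equiv\kappa$, such that $P_k\prec P_l$ implies $k<l$, together with {\sl values} $\mu_k\equiv x_k\pmod 2$, $|\mu_k|\leq x_k$. It is {\sl standard} if $t_k-x_k$ is non-decreasing. A word may be {\sl reordered} by repeatedly interchanging consecutive incomparable entries. In an interchange, the entry of smaller position keeps its value $\mu$, and the value $\mu'$ of the other becomes $2\mu-\mu'$. A word is {\sl valid} if
\begin{align}
|\mu_{k+1}-\mu_k|&\leq d(P_k,P_{k+1})&&\text{in all reorderings},\label{v1}\\
|\mu_k-\kappa|&\leq t_k&&\text{in the standard reorderings}.\label{v2}
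\end{align}

A word defines extended segments $([A_k,B_k]_\rho,l_k,\eta_k)$ in the sense of \cite{At22}, by
$$A_k=\tfrac{t_k+x_k}2-1,\qquad B_k=\tfrac{t_k-x_k}2,\qquad \mu_k=(-1)^{\sum_{j<k}(x_j-1)}\eta_k(x_k-2l_k).$$
The use of $\mu_k$ in place of $(l_k,\eta_k)$ is taken from \cite{BS25}. Let $w$ be a family of words, one listing the summands of each line, which satisfies the sign condition $\prod(-1)^{[x_k/2]+l_k}\eta_k^{x_k}=1$. Denote by $\pi(w)$ the {\sl Aubert dual} of the representation that \cite{At22} attaches to these extended segments. We need the following results, which build on the work of M\oe glin and of Xu (\cite{X17}, \cite{X21}). In (A2) and (A4), a word with $\kappa=0$ is specified only up to a common sign of its values. This sign will play no role.

\begin{enumerate}
\item[(A1)] $\Pi_\psi$ consists of the $\pi(w)$ with all words valid, and reordering does not change $\pi(w)$ (\cite[Theorems 1.2--1.4, Section 4]{At22}).

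\item[(A2)] For standard words, $\pi(w)$ is the representation $\pi(\CE)$ of \cite{At22}, where $\CE$ has the segments $[A_k,-B_k]_\rho$ in the opposite order. Their values are $\mu_k$ if $\kappa=0$, and $1-\mu_k$ if $\kappa=1$ (\cite[Section 6]{At22}).

\item[(A3)] Given a valid standard word and a point with $x,t\geq1$ and $x+t\equiv\kappa$, insert two copies of the point right after the entries with $t_k-x_k\leq t-x$. For some common value of the two copies, the new word is valid (\cite[Theorem 4.4]{At22b}).

\item[(A4)] Points of time $0$ are said to lie on the {\sl ground}; they contribute nothing to $\psi$. Consecutive entries $Q\prec P$ form a {\sl tight pair} if $\mu_P-\mu_Q=\delta(t_P-t_Q)$ with $\delta=\pm1$. Let $Z_+=Q+(m,m)$ and $Z_-=P-(m,m)$ be the right and left corners of the rectangle $\{z:Q\leq z\leq P\}$. The following operations on valid words preserve $\pi(w)$ (\cite[Section 5.2]{At22}, \cite[Section 3]{At23}):
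\begin{itemize}
\item putting a ground entry of value $\kappa$ in front;
\item replacing a tight pair by $Z_+,Z_-$, with values $\mu_Q-\delta m$, $\mu_P-\delta m$. If $Z_-$ has position $0$, it is deleted and the later values are negated.
\end{itemize}

\item[(A5)] If $\pi\in\Pi_\psi$ embeds in $\rho\ab^y\rtimes\sigma$ with $y$ real, then $y=\frac{x-t}2$ for a summand $(x,t)$ of the line $\rho$ (\cite[Proposition 8.3]{X17}).

\item[(A6)] The character of $\pi(\CE)$ is computed line by line. On a line with a single extended segment $([A,B]_\rho,l,\eta)$, of length $t$, its value is $(-1)^{[t/2]+l}\eta^t$ (\cite[Theorem 1.2, Section 3]{At22}).
\end{enumerate}

\subsection{Complex places}\label{complex}
Put $\chi_m(z)=(z/\sqrt{z\bar z})^m$. For $\pi\in\Pi_\psi$, the parameter $\phi_\pi$ is obtained from $\phi_\psi$ by replacements
\begin{equation}\label{cx}
\phi_{S_d\oplus S_{d+2}}\ \rightsquigarrow\ \phi_{(\chi_1\oplus\chi_{-1})\otimes S_{d+1}},
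\end{equation}
in each of which $d$ is odd and $1\otimes S_d$ is a summand of $\psi$. Indeed, for bounded $\psi$ the packet is irreducibly induced from a Barbasch--Vogan packet (\cite{MR17}), whose $L$-parameters are listed in \cite[Section 2.7]{B17}.

Unbounded summands change nothing. From each dual pair of them, choose the one whose holomorphic exponents have real part in $(0,\frac12)+\BZ$. The corresponding representation of the general linear group is irreducible (\cite[I.9]{MW89}), and no root of the unipotent radical is integral. So the induced representation is irreducible, with the expected parameter (\cite[Lemme 2.3]{MR17}).

\section{A Combinatorial Model for Local Arthur Packets}

\subsection{Plays}
Fix $\kappa\in\{0,1\}$. The points $(x,t)\in\BZ_{\geq0}^2$ with $x+t\equiv\kappa\pmod2$ are {\sl vertices}. The other points with $x,t\geq1$ are {\sl cells}. The {\sl corners} of a cell $(x,t)$ are $(x\pm1,t)$ and $(x,t\pm1)$. For distinct cells $y\leq y'$ we also write $y\prec y'$. The relation $\prec$ remains a partial order.

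A {\sl row} is a sequence of signs $e_1,e_2,\ldots$, with {\sl heights} $h_x=e_1+\cdots+e_x$. It is {\sl initial} if $h_x=\kappa$ for all $x\equiv\kappa\pmod 2$. There are two kinds of moves.
\begin{itemize}
\item A {\sl flip} at a vertex $(x,t)$, $x\geq1$, negates all $e_y$ with $y>x$. Its {\sl value} is $h_x$. It is {\sl pure} if $e_1=\cdots=e_x$.
\item A {\sl swap} at a cell $(x,t)$ exchanges $e_x$ and $e_{x+1}$, which must be different.
\end{itemize}
A {\sl play} is an initial row followed by finitely many moves, such that no cell is used twice, and a move at $z$ precedes a move at $z'$ whenever $z\prec z'$. Its {\sl word} is the sequence of its flips with their values.

\begin{defn}\label{reach}
Fix a type and a set $J$ of indices. A $J$-play is a play with $\kappa=0$ in which each flip is charged to some $j\in J$, so that the flips charged to $j$ have time $b_j$ and the sum of their positions is at most $a_j$. Let $R(J)$ be the largest $x+t$ such that some $J$-play has a pure flip at $(x,t)$, and let $R(\emptyset)=0$. Put
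$$R_i=R(\{j:\ b_j<b_i\}).$$
\end{defn}

Incomparable moves commute. Hence the moves of a play can be made in any order compatible with $\prec$, for example chronologically, and this changes the word exactly by reordering. A flip on the ground takes initial rows to initial rows. So it can be inserted at the start, or removed from there, without affecting what follows. We will also use the following remark.
\begin{equation}\label{principle}
\parbox{0.85\textwidth}{Whether $e_x=e_{x+1}$ at a given moment depends only on which flips of position $x$, and which swaps of position $x\pm1$, have been made.}
\end{equation}
To compare two such moments, pass through the intersection of the two sets of moves; the remaining moves preserve $e_xe_{x+1}$.

A {\sl stage} of a play is a set $\CB$ of flips which is closed downwards for $\prec$. Let $\Omega(\CB)$ be the set of vertices $z$ such that $z\prec P$ for no $P\in\CB$, and $P\prec z$ for no flip $P\notin\CB$. Given a finite set $Z\subset\Omega(\CB)$ of pairwise incomparable vertices, make the moves in $\CB$ and all moves that are $\prec$ an element of $\CB\cup Z$. For $z=(x,t)\in Z$, let $h(z)$ be the height $h_x$ of the resulting row. This does not depend on $Z$, since the flips made are those of $\CB$, and a swap of position $x$ has been made exactly when it is $\prec z$. A flip at $z$ which is the last one of $\CB$, or the first one after $\CB$, has value $h(z)$.

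\begin{lem}\label{lip}
\begin{enumerate}
\item On $\Omega(\CB)$ we have $|h(z)-h(z')|\leq d(z,z')$.
\item A cell with corners in $\Omega(\CB)$ is swapped if and only if its top and bottom corners have different heights. In that case $h=\delta t+c$ on its corners, with $\delta=\pm1$.
\item If a vertex $(x,t)$ carries no flip, and the cells $(x,t\pm1)$ and one of the cells $(x\pm1,t)$ are swapped, then the fourth is also a swapped cell.
\end{enumerate}
\end{lem}

\begin{proof}
The heights of incomparable vertices are read from one row. If $z\prec z'$, join them by $t'-t$ diagonal steps, which stay in $\Omega(\CB)$. This proves (1). Between the readings at the bottom and top corners of a cell only swaps are made, and only a swap at that cell affects the height. This proves (2). For (3), let $\CB$ consist of the flips of time $<t$. All the corners concerned lie in $\Omega(\CB)$. Swapped cells with a common edge have the same $\delta$ and $c$, so (2) applies to the fourth cell.
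\end{proof}

\begin{prop}\label{words}
A word with positive times is valid if and only if it is the word of a play.
\end{prop}

\begin{proof}
For a play, \eqref{v1} follows from Lemma \ref{lip}. Condition \eqref{v2} is clear if $x_k\leq t_k$. Otherwise put $g=(x_k-t_k,0)$. In a standard order, the flips before $P_k$ satisfy $x-t\geq x_k-t_k$. Hence $g$ lies in the region $\Omega$ of that stage and $h(g)=\kappa$. Lemma \ref{lip} gives \eqref{v2}. This half of the proof allows flips on the ground.

Conversely, take a valid word and a large $C$. By (A3), insert a pair of equal entries at every vertex with $x,t\geq1$ and $x+t\leq C$. An entry keeps its value when it passes a pair. Reorder by time. Let $g_t(x)$ and $g_t^+(x)$ be the values of the pair at $(x,t)$ when it stands before, respectively after, the original entries of time $t$. Put $g_t(0)=g_t^+(0)=0$ and $g_0^+=\kappa$. We claim that
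$$|g_t^+(x)-g_{t+1}(x\pm1)|=1.$$
The difference is odd. If one position is $0$, use $|\mu|\leq x$. Otherwise, for $t\geq1$ the two pairs can be made consecutive, and \eqref{v1} applies. For $t=0$, note that in a standard order a pair of time $1$ is preceded only by entries of at least its position. It keeps its value when moved to the front, and \eqref{v2} applies.

Start with an initial row with heights $g_0^+$ and $g_1$. At time $t=1,2,\ldots$, make the flips at the original entries of time $t$. These turn $g_t$ into $g_t^+$. They have the required values, because consecutive entries at the same point have equal values. Then swap at the cells $(x,t)$ with $x+t<C$ and $h_x\neq g_{t+1}(x)$. By the claim, this is possible and produces $g_{t+1}$.
\end{proof}

Thus $R(J)$ is found by inspecting finitely many words. The word consisting of $(x,t)$ with value $x$ is valid for $\kappa=0$ and $x\leq t$. Hence, for $J\neq\emptyset$,
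\begin{equation}\label{bounds}
\max_{j\in J}\big(b_j+\min(a_j^*,b_j)\big)\ \leq\ R(J)\ \leq\ \max_{j\in J}\,(b_j+a_j^*).
\end{equation}

\subsection{Tight pairs}
A play is {\sl causal} if for each swap at $(x,t)$ with $t\geq2$ there is a flip at $(x,t-1)$ or a swap at one of $(x\pm1,t-1)$.

\begin{lem}\label{tight}
Every valid word is the word of a causal play. Suppose that a causal play has a flip at $P$ and a swap at $P-(0,1)$. After inserting a ground flip if necessary, and reordering, the flips before $P$ are those $\prec P$, and the last of them forms a tight pair with $P$.
\end{lem}

\begin{proof}
Choose a play for which the sum of the times of the swaps is least. A swap at $(x,t)$ violating causality commutes back to $(x,t-2)$. There it stays, or cancels another swap, or is absorbed in the initial row. No value changes, and this contradicts minimality.

For the second assertion, let $\CB$ be the set of flips $\prec P$. Causality gives swapped cells $y_0=P-(0,1),y_1,y_2,\ldots$, each diagonally below the preceding one, such that the bottom corner of the last carries a flip or lies on the ground. Let $z_l\prec P$ be the bottom corner of $y_l$. Let $k$ be the first index such that $z_k$ is on the ground or $z_k\leq Q$ for some $Q\in\CB$. No $z_l$ with $l\leq k$ is $\prec$ a flip $Q'\in\CB$: for $l=0$ this is impossible, and for $l>0$ it would give $z_{l-1}\leq Q'$. So the corners of $y_0,\ldots,y_k$ lie in $\Omega(\CB)$, and Lemma \ref{lip} gives
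$$|h(P)-h(z_k)|=t_P-t_{z_k}.$$
If $z_k\leq Q\in\CB$, take $Q$ maximal for $\leq$ and make it last in $\CB$. Since $|h(Q)-h(z_k)|\leq t_Q-t_{z_k}$, the pair $Q,P$ is tight. Otherwise insert a ground flip at $z_k$, and move it to the end of $\CB$.
\end{proof}

The next two lemmas relate tight pairs to $R(J)$. The {\sl cost} of a play is the sum of the positions of its flips.

\begin{lem}\label{compress}
Let $Q$, with value $\mu$, be the last flip of a $J$-play, or a ground flip following a $J$-play. Then $t_Q+|\mu|\leq R(J)$.
\end{lem}

\begin{proof}
Take a counterexample of least cost whose last move is $Q=(c,t_Q)$. By \eqref{bounds}, $\mu\neq0$. Let $\CB$ be the set of the other flips. No $L\in\CB$ satisfies $L\geq Q$. Otherwise a maximal such $L$ has $t_L+|h(L)|\geq t_Q+|\mu|$, and we could drop $Q$ and end with $L$.

Call a cell $(x,t)$ {\sl rigid} if $e_x=e_{x+1}$ after the moves of time $<t$. Its left and right corners then have different heights, and its top and bottom corners have equal heights.

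{\bf Claim 1:} {\it If $z=(x,t)$ carries a flip and $x\geq2$, then $t\geq1$ and $(x-1,t)$ is rigid.}

Let $z=Q$. Then $Q'=Q-(2,0)$ lies in $\Omega(\CB)$. We have $h(Q')\neq h(Q)$, since otherwise we could flip at $Q'$ instead. The claim follows from \eqref{principle}. Now let $z\neq Q$, and suppose that $(x-1,t)$ is not rigid. In chronological order, the flip at $z$ has the same effect as a flip at $(x-2,t)$ together with the exchange of $e_{x-1}$ and $e_x$. So move the flip to $(x-2,t)$, omitting it if $x=2$, and add or remove the swap at $(x-1,t)$. The final row is unchanged up to sign. No new move is $\succ Q$, because $z\not\geq Q$. This is a cheaper counterexample.

Keeping the flips and $|\mu|$ fixed, choose the play so as to minimize the sum of the positions of the rigid cells in the region $x+t<c+t_Q$.

{\bf Claim 2:} {\it If $z=(x,t)$ carries no flip, $x\geq1$, and $(x+1,t)$ is a rigid cell in that region, then one of $(x,t\pm1)$ is a rigid cell.}

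Otherwise the four diagonal neighbors of $z$ have the same height, in the stage of the flips of time $<t$. Add or remove the swap at each of $(x,t\pm1)$; for $t=1$, the lower change is made in the initial row. This changes $h(z)$ and no other height. Now $(x+1,t)$ is not rigid, and only $(x-1,t)$ can have become rigid. This contradicts minimality.

We construct vertices $z_c=Q,z_{c-1},\ldots,z_0$, with $z_x$ of position $x$ and consecutive ones diagonal neighbors.
\begin{itemize}
\item From a flipped $z_x$ with $x\geq2$, go to the top corner and then to the left corner of the cell given by Claim 1.
\item From a flipped $z_1$, go to either neighbor of position $0$.
\item If a step ends at an unflipped $z_x$ with $x\geq1$, then $z_x$ has a rigid cell on its right. Go to the left corner of the cell given by Claim 2.
\end{itemize}
At every unflipped $z_x$ with $0<x<c$, the heights of $z_{x-1}$ and $z_{x+1}$ differ. Make all moves that are $\prec$ some $z_x$. By \eqref{principle}, $e_x=e_{x+1}$ for every unflipped $z_x$ with $0<x<c$. Next make one flip at each $z_x$ with $0<x<c$ and $e_x\neq e_{x+1}$. The flip at $Q$ is now pure. Hence $R(J)\geq c+t_Q\geq|\mu|+t_Q$, a contradiction.
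\end{proof}

\begin{lem}\label{build}
Let $J=\{j:b_j<b_i\}$ and suppose that $2\leq b_i\leq a_i+R_i$. Suppose also that $b_i\leq a_i$, or that no $b_j$ equals $b_i-1$. Then there is a valid word with $\kappa=0$ consisting of the flips of a $J$-play, at distinct points, followed by $P=(x,b_i)$ with $x\leq a_i$, in which $P$ forms a tight pair with its predecessor. When the $J$-play is empty, the predecessor is a ground entry.
\end{lem}

\begin{proof}
Write $b=b_i$, $a=a_i^*$ and $X=b-a$. Since $X$ and $R_i$ are even, $X\leq R_i$. If $X\leq0$, take $(2,0),(b,b)$ with values $0,b$.

Next suppose that $0<X\leq b_j$ for some $j\in J$, so that $2\leq b-b_j\leq a$. For even $b_j$ take $(2,b_j),(b-b_j,b)$ with values $0,b-b_j$. For odd $b_j$ take $(1,b_j),(b-b_j-1,b)$ with values $-1,b-b_j-1$.

Finally suppose that $X>0$ and $b_j<X$ for all $j\in J$. Take a $J$-play of least cost ending with a pure flip $Q=(c,t)$ with $c+t\geq X$. We may assume that its value is $c$. All other flips have position plus time less than $X$. For if not, let $L$ be a maximal exception. It is incomparable with $Q$. If $x_L\geq c$, move $L$ past $Q$ and drop it. If $x_L<c$, then $L$ is pure when made just before $Q$, and we can drop $Q$. It follows that $c+t=X$, since otherwise we could flip at $Q-(2,0)$. Two flips at one point could be made consecutive and cancelled, so the flips are at distinct points.

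Discard the swaps that are not $\prec$ a flip. All moves now have position plus time at most $X$. In the final row, $e_{X+2k-1}\neq e_{X+2k}$ for $k\geq1$, and we may choose the initial row so that $e_{X+2k-1}=-1$. For $k=1,\ldots,a$ in turn, carry this sign to position $k$ by exchanges at the cells
$$(X+2k-2,1),\ (X+2k-3,2),\ \ldots,\ (k,X+k-1),$$
omitting exchanges of equal signs. Then flip at $P=(a,b)$. This is a play, and $P$ has value $-a$. Since $b-t=c+a$, the pair $Q,P$ is tight.
\end{proof}

\section{On Local Normalizing Factors}

Let $\tau$ be an $L$-parameter of $\GL_a$ with exponents in $(-\frac12,\frac12)$, and let $s_0\geq\frac12$. For an $L$-parameter $\phi$, let $p(\phi)$ be the order of the pole at $s_0$ of
$$r(s,\phi)=L(s,\tau\otimes\phi)/L(s+1,\tau\otimes\phi),$$
a zero being counted negatively. It is additive in $\tau$ and in $\phi$.

\subsection{Intertwining operators}

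\begin{lem}\label{io}
For any irreducible representation $\pi$ of $\Sp_{2n}(F_v)$, the standard intertwining operator $M(s)$ on $\tau\ab^s\rtimes\pi$ has a pole of order at least $p(\phi_\pi)$ at $s_0$.
\end{lem}

\begin{proof}
The Langlands data of $\tau\ab^s\otimes\pi$ consist of a parabolic subgroup $P_1$, a tempered representation of its Levi subgroup, and an exponent $\lambda(s)$. Let $P_0$ have the same Levi subgroup and make $\lambda(s_0)$ dominant. The normalized operators (\cite[Section 2.3]{Ar13}) satisfy
$$N_{\ol P_0|P_0}=N_{\ol P_0|\ol P_1}\,N_{\ol P_1|P_1}\,N_{P_1|P_0}.$$
The left side is holomorphic and nonzero at $s_0$. The outer factors on the right are holomorphic there, since they involve only coroots on which $\lambda(s_0)$ is non-negative. So the middle factor does not vanish at $s_0$. Up to a unit, it is the surjection onto $\tau\ab^s\rtimes\pi$ followed by $r(s,\phi_\pi)^{-1}M(s)$. Here we use that $L(2s,\tau,\wedge^2)$ and $L(2s+1,\tau,\wedge^2)$ are units at $s_0$.
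\end{proof}

\subsection{Langlands parameters in local packets}
In the next two statements the field is $p$-adic. Variants of the following lemma appear in \cite{At23} and \cite{HLLZ}, and the induction after it is modeled on those papers.

\begin{lem}\label{top}
Let $\CE$ be an extended multi-segment with all $B_k\geq0$, ordered so that $B_k$ is non-decreasing. Let $([A,B]_\rho,l,\eta)$, with $l\geq1$, be the last entry with $B_k=B$. Define $\CE^-$ by replacing it with $([A-1,B+1]_\rho,l-1,\eta)$, which is omitted if empty. If $\pi(\CE)$ and $\pi(\CE^-)$ are nonzero, then $\pi(\CE)\into\Delta_\rho[B,-A]\rtimes\pi(\CE^-)$, where $\Delta_\rho$ denotes the Steinberg representation of a segment.
\end{lem}

\begin{proof}
By definition (\cite[Section 3]{At22}), both representations are obtained by shifting the segments far apart and lowering them again, in increasing order. A segment $[A_k',B_k']$ is lowered by one by taking the derivatives at $B_k',\ldots,A_k'$. At an intermediate step, let $\pi,\pi^-$ be the two representations, let $[A',B']$ be the current shift of $[A,B]$, and put $\Delta=\Delta_\rho[B',-A']$. At the start, $\pi\into\Delta\rtimes\pi^-$ by the explicit Langlands data. We check that this persists for the next representations $\pi_1,\pi_1^-$.

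When another segment is lowered, the derivatives are taken at exponents $y$ with $0<y<B'$ or $y\geq B'+2$. The corresponding product $\xi$ of the $\rho\ab^y$ commutes with $\Delta$. From $\pi^-\into\xi\rtimes\pi_1^-$ we get $\pi\into\xi\times\Delta\rtimes\pi_1^-$, and Frobenius reciprocity gives $\pi_1\into\Delta\rtimes\pi_1^-$.

When $[A',B']$ is lowered, apply the corresponding Jacquet functors to the embedding. By (A5) and the geometric lemma, those at $B'$ and $A'$ act only on $\Delta$, and the others only on $\pi^-$. Exactness gives $\pi_1\into\Delta_\rho[B'-1,-A'+1]\rtimes\pi_1^-$.
\end{proof}

\begin{prop}\label{lpar}
Let $\psi$ be of good parity and $\pi=\pi(w)\in\Pi_\psi$.
\begin{enumerate}
\item If $T$ is the largest time on a line, the exponents of $\phi_\pi$ on that line satisfy $|y|\leq\frac{T-1}2$. Moreover $\|\phi_\pi\|\leq\|\phi_\psi\|$.
\item Let $z=(x,t)$ be a vertex for the line $\rho$, with $x\geq1$ and $t\geq2$. Take $\tau=\rho\otimes S_x$ and $s_0=\frac{t-1}2$. If $p(\phi_\psi)>p(\phi_\pi)$, then every causal play with the word of that line has a swap at $z-(0,1)$.
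\end{enumerate}
\end{prop}

\begin{proof}
By the Clebsch--Gordan formula, a summand $(x',t')$ of the line $\rho$ contributes $1$ to $p(\phi_\psi)$ if $|x-x'|\leq t'-t\leq x+x'-2$, and $0$ otherwise. Put $U=t+x$ and $V=t-x$, and write $[\,\cdot\,]$ for an indicator. The contribution is
\begin{equation}\label{contrib}
[U'\geq U]\,[V'\geq V]-[V'\geq U].
\end{equation}

Fix causal plays for all lines, and argue by induction on the sum of the squares of the times. If all times are $1$, then $\phi_\pi=\phi_\psi$. Otherwise choose a line with largest time $T\geq2$, and a flip $P$ of time $T$ on it. Discard the swaps of time $\geq T$ from its play.

{\bf Case 1:} {\it There is a swap at $P-(0,1)$.} Lemma \ref{tight} gives a tight pair $Q,P$, and (A4) gives a new word and a parameter $\psi'$ with $\pi\in\Pi_{\psi'}$. The sum of the squares of the times has decreased. By \eqref{contrib}, $p(\phi_\psi)-p(\phi_{\psi'})$ is $1$ if the chosen line is $\rho$ and $z-(0,1)$ is a cell of the rectangle. It is $0$ otherwise. A summand $(x',t')$ contributes $x'(t'^3-t')\dim\rho/12$ to $\|\phi_\psi\|^2$. For each cell, the contributions of its top and bottom corners exceed those of its left and right corners. Summing over the rectangle gives $\|\phi_{\psi'}\|\leq\|\phi_\psi\|$. It therefore suffices to find a causal play for the new word whose swaps are the old ones outside the rectangle.

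In the stage between $Q$ and $P$, Lemma \ref{lip} forces $h=\mu_Q+\delta(t-t_Q)$ on the rectangle. As $h$ vanishes at position $0$, the rectangle lies in $x\geq0$, and all its cells are swapped. Arrange that these swaps are exactly the moves between $Q$ and $P$. The signs $e_y$ with $x_{Z_-}<y\leq x_{Z_+}$ are all $-\delta$ before $Q$ and all $\delta$ after $P$, and the other signs are restored. Flips at $Z_+$ and $Z_-$ have the same effect, and have the values in (A4). This gives the new play.

A remaining swap can lose its cause only if its bottom corner is on an upper side of the rectangle. That corner is not $P$. If it carries a flip, as $Z_\pm$ now do, there is nothing to prove. Otherwise Lemma \ref{lip}(3), applied to the old play, supplies a cause outside the rectangle.

{\bf Case 2:} {\it There is no swap at $P-(0,1)$.} Order the moves by $t-x$, with $P$ first among the flips with the same $t-x$. The flip $P$ commutes with the swaps for which $t-x$ is smaller by one. So we may relocate it at $P-(0,2)$. We obtain a causal play with the same swaps and values, whose word is again standard. If $T=2$, absorb the ground flip in the initial row.

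By (A2) and Proposition \ref{words}, the two words correspond to $\CE$ and $\CE^-$ as in Lemma \ref{top}, apart from the condition $B_k\geq0$. A common shift achieves that condition, and only shifts the Langlands data (\cite[Theorem 1.3]{At22}). The Steinberg representation in Lemma \ref{top} has exponent $-\frac{T-1}2$. By induction, no exponent of $\pi(\CE^-)$ on this line is smaller. Hence $\phi_\pi$ is obtained from the parameter of $\pi(\CE^-)$ by adding two summands of exponents $\pm\frac{T-1}2$. The same two summands are added to $\phi_\psi$. Both assertions follow by induction.
\end{proof}

\begin{prop}\label{local}
Let $\psi$ be as in \eqref{ap}, let $v$ be finite or complex, and let $\pi_v\in\Pi_{\psi_v}$. Take $\tau=\tau_{i,v}$ and $s_0=\frac{b_i-1}2$, where $b_i\geq2$. If $p(\phi_{\psi_v})>p(\phi_{\pi_v})$, then $b_i\leq a_i+R_i$.
\end{prop}

\begin{proof}
The inequality holds with $\tau$ replaced by one of its irreducible summands.

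Let $v$ be complex, and write that summand as $\chi_m\ab^y$ with $|\mathrm{Re}\,y|<\frac12$. The denominators of $r$ for the two sides of \eqref{cx} are units at $s_0$. The numerators agree if $m\neq0$. If $m=0$, their ratio is a constant multiple of $(s+y-\frac{d+1}2)^{-1}$. So $b_i=d+2$, where $d=b_j$ for some $j$. By \eqref{bounds}, $R_i\geq b_i-1$.

Let $v$ be finite. Only the good parity part of $\psi_v$ matters. Since the exponents of $\tau$ lie in $(-\frac12,\frac12)$, the summand is $\rho\otimes S_x$, where $P=(x,b_i)$ is an entry of the word of the line $\rho$. By Proposition \ref{lpar} and Lemma \ref{tight}, there is a play ending in a tight pair $Q,P$. Its flips before $P$ come from summands of the $\tau_{j,v}$ with $b_j<b_i$, except that $Q$ may lie on the ground.

If $\kappa=1$, replace each row by $(1,-e_1,-e_2,\ldots)$ and raise all positions by one. This gives a play with $\kappa=0$ and values $1-\mu$, and the pair stays tight. Since $\dim\rho\geq2$, a new position $x'+1$ is at most $\dim(\rho\otimes S_{x'})$. In both cases Lemma \ref{compress} applies to $Q$, and
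$$b_i=t_Q+|\mu_P-\mu_Q|\leq t_Q+|\mu_Q|+a_i\leq R_i+a_i.\qedhere$$
\end{proof}

One more local fact is needed for the construction of cusp forms.

\begin{lem}\label{unique}
Let $v$ be finite, let $\tau$ be an irreducible tempered representation of $\GL_a(F_v)$, and let $s>\frac{a-1}2$. For an irreducible $\pi$, there is at most one irreducible $\pi'$ with $\pi\into\tau\ab^{-s}\rtimes\pi'$.
\end{lem}

\begin{proof}
Call a representation of a general linear group negative if all exponents in its cuspidal support are negative. Thus $\tau^-=\tau\ab^{-s}$ is negative. Write $\pi'\into\xi\rtimes\sigma$, with $\xi,\sigma$ irreducible and $\xi$ negative of maximal rank. By the geometric lemma, the negative part of largest rank in the Jacquet modules of $\tau^-\times\xi\rtimes\sigma$ is $(\tau^-\times\xi)\otimes\sigma$. The corresponding part for $\pi$ is a nonzero subrepresentation of it. Since $\tau^-\times\tau^-$ is irreducible, the socle of $\tau^-\times\xi$ is irreducible and determines $\xi$ (\cite[Section 3]{KKKO15}, see \cite[Section 2]{LM18} for $p$-adic groups). So $\pi$ determines $\xi$ and $\sigma$. The same Jacquet module computation shows that $\pi'$ is the only irreducible subrepresentation of $\xi\rtimes\sigma$.
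\end{proof}

\section{On Cuspidal Types over Totally Imaginary Fields}

\subsection{The criterion}

\begin{thm}\label{main}
Let $F$ be a totally imaginary number field and let $(\ul a,\ul b)$ be a type. There is a global Arthur parameter of this type whose packet has a cuspidal member if and only if
$$b_i\leq a_i+R_i\qquad\text{for }1\leq i\leq r.$$
\end{thm}

Since $R_i$ is even, $a_i$ may be replaced by $a_i^*$ in the inequality. Hence \eqref{bounds} gives the following closed form.

\begin{cor}\label{gap}
Over a totally imaginary field, a cuspidal type satisfies \eqref{gapcond} for every $i$. The converse holds if $a_j\leq b_j+1$ for all $j$ with $b_j<\max_ib_i$.
\end{cor}

\begin{proof}[Proof of necessity in Theorem \ref{main}]
Let $\pi\in\Pi_\psi$ be cuspidal, and suppose that $b_i>a_i+R_i$. Then $b_i\geq2$, and by \eqref{bounds} no $b_j$ equals $b_i-1$. Put $s_0=\frac{b_i-1}2$, and let $M(s)$ be the global intertwining operator on $\tau_i\ab^s\rtimes\pi$. With completed $L$-functions,
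$$\prod_vr(s,\phi_{\psi_v})=\prod_{j=1}^r\frac{L(s-\frac{b_j-1}2,\tau_i\times\tau_j)}{L(s+\frac{b_j+1}2,\tau_i\times\tau_j)}.$$
At $s_0$ the denominators are finite. The numerators are evaluated at points of $\frac12\BZ$ other than $\frac12$, so they do not vanish. The one with $j=i$ has a pole. The partial $L$-function ratio $L^S(2s,\tau_i,\wedge^2)/L^S(2s+1,\tau_i,\wedge^2)$ does not vanish at $s_0$ (see \cite{Sh10} for these facts). By Lemma \ref{io} and Proposition \ref{local}, each local operator has a pole of order at least $p(\phi_{\psi_v})$. Hence $M(s)$ has a pole at $s_0$.

The inducing data are cuspidal and $s_0>0$. So the Eisenstein series has a nonzero square-integrable residue at $s_0$ (\cite[IV.3.11]{MW95}). Let $\psi^+$ be the parameter of one of its constituents. The isobaric sum attached to $\psi^+$ is that of $\psi$ with $\tau_i\ab^{s_0}\boxplus\tau_i\ab^{-s_0}$ added. By \cite{JS81}, the multiplicity of $(\tau_i,b_i)$ in a parameter equals the multiplicity of $\tau_i\ab^{s_0}$ in its isobaric sum minus that of $\tau_i\ab^{s_0+1}$. So $(\tau_i,b_i)$ occurs twice in $\psi^+$, which is impossible.
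\end{proof}

\subsection{Construction of cuspidal members}
We now prove sufficiency. Assume that $b_i\leq a_i+R_i$ for all $i$. Call an index $k$ even or odd according to the parity of $b_k$, and put $c_k=2$ or $1$ accordingly. The sum $\sum_ka_k$ is odd. Fix an index $o$ with $a_o$ odd. Let $I_0$ be the set of $i$ such that $b_i>a_i$ and $b_{j(i)}=b_i-1$ for some index $j(i)$, which we fix. Let $I_1$ be the set of the other $i$ with $b_i\geq2$. Constant terms involving $\tau_i$ will be excluded by a local component if $i\in I_1$, and by a root number if $i\in I_0$.

\medskip
{\bf Step 1: Local parameters.}
Choose distinct finite places $v_i$ for $i\in I_1$, $w_k$ for $1\leq k\leq r$, $u_{kl}$ for $k$ even and $l$ odd, and $v_0$. At each of them we define multiplicity free parameters $\phi_j$ of dimension $a_j$. All their summands are symplectic for even $j$ and orthogonal for odd $j$. First we prescribe some summands.
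\begin{itemize}
\item At $v_i$, take the word of Lemma \ref{build}. Put $S_x$ in $\phi_j$ for each flip of position $x$ charged to $j$, with $P$ charged to $i$.
\item At $w_k$, put $S_{c_k}$ in $\phi_k$. If $k\neq o$, also put the nontrivial unramified quadratic character in $\phi_o$.
\item At $u_{kl}$, put $S_2$ in $\phi_k$ and the trivial character in $\phi_l$.
\item At $v_0$, let $\phi_j=S_{a_j}$ if $a_j\equiv b_j\pmod2$. Otherwise let $\phi_j$ be an irreducible orthogonal representation of the Weil group.
\end{itemize}
Fill up the $\phi_j$ with pairwise distinct irreducible two-dimensional representations of the correct sign, induced from the unramified quadratic extension. If one dimension remains, use a ramified quadratic character. Finally twist all $\phi_j$ by $\prod_j\det\phi_j$. Since $\sum_ja_j$ is odd, the product of the determinants becomes trivial.

At $v_i$, choose $\pi_{v_i}$ in the packet of $\oplus_j\phi_j\otimes S_{b_j}$ as follows. Use the word of Lemma \ref{build} on the line of the prescribed summands, and any valid words on the other lines. Some line has $\kappa=0$ and an odd sum of positions. Negating its word if necessary, we satisfy the sign condition. We claim that
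\begin{equation}\label{noemb}
\pi_{v_i}\ \text{ embeds in no representation }\ \phi_i\ab^{-(b_i-1)/2}\rtimes\sigma.
\end{equation}
By (A4), $\pi_{v_i}$ also lies in a packet whose times on the prescribed line are at most $b_i-1$. By Proposition \ref{lpar}(1), its exponents on that line are at least $-\frac{b_i-2}2$. Apply the geometric lemma to its standard module, and Casselman's criterion to the tempered part. Every general linear component of a Jacquet module of $\pi_{v_i}$ supported on that line then has mean exponent at least $-\frac{b_i-2}2$. The summand of $\phi_i$ given by $P$ would contribute one of mean exponent $-\frac{b_i-1}2$. This proves \eqref{noemb}.

\medskip
{\bf Step 2: Globalization.}
By weak approximation, choose characters $\omega_j$ of order at most two, for $j$ odd, with the local components $\det\phi_j$. We take $\omega_o$ to be the product of the others. The $\phi_j$ are discrete parameters for $\SO_{a_j+1}$, for the quasi-split $\SO_{a_j}$ attached to $\omega_j$, or, after twisting by $\omega_j$, for $\Sp_{a_j-1}$.

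Discrete series representations of a semisimple group at finitely many finite places are components of a cuspidal representation, if arbitrary ramification is allowed elsewhere (\cite{Cl86}; see also \cite{Sh12}). For the torus $\SO_2$ this is elementary. The Arthur parameter of the resulting representation is simple and generic. Indeed, its localization at $v_0$ has the infinitesimal character of an irreducible parameter, and a Steinberg representation does not lie in the packet of a character. We obtain cuspidal $\tau_j$ of the correct sign with $\tau_{j,v}=\phi_j$ at the chosen places. They are pairwise distinct, because of the places $w_k$. So they define a parameter $\psi$ of type $(\ul a,\ul b)$.

The root numbers $\varepsilon_{kl}$, for $k$ even and $l$ odd, can be prescribed arbitrarily without changing the components at the $v_i$ and $w_k$. Let $S$ contain the chosen, ramified and archimedean places. Twist $\tau_k$ by a quadratic character $\nu$ which is unramified at the places $u_{kl}$ and trivial at the other places of $S$. For $v\notin S$, the local root number of $\tau_k\nu\times\tau_l$ is $\nu_v(-1)^{a_ka_l/2}$, and the product of these is $1$. At $u_{kl'}$, the two-dimensional induced summands are unchanged by the twist. The remaining summand of $\phi_k$, tensored with $\phi_l$, has odd conductor exactly when $l=l'$. Hence $\varepsilon_{kl}$ changes sign exactly when $\nu$ is nontrivial at $u_{kl}$.

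\medskip
{\bf Step 3: The representation.}
For $i\in I_0$, let $k(i)$ be the even one of $i$ and $j(i)$. Let $\psi^i$ be obtained from $\psi$ by replacing $b_i$ with $b_i-2$, which is positive. Consider the places $v=v_{i'}$, $i'\in I_1$. Since $b_i>a_i$, Lemma \ref{unique} shows that there is at most one $\pi'_v\in\Pi_{\psi^i_v}$ with $\pi_v\into\tau_{i,v}\ab^{-(b_i-1)/2}\rtimes\pi'_v$. If it exists at all these places, put
$$\delta_i=\prod_{i'\in I_1}\langle\alpha_{k(i)},\pi_{v_{i'}}\rangle\langle\alpha_{k(i)},\pi'_{v_{i'}}\rangle.$$
Otherwise put $\delta_i=1$. The pairs $\{i,j(i)\}$ are distinct. By Step 2 we may arrange that
\begin{equation}\label{root}
\varepsilon_{i,j(i)}=-\delta_i\quad(i\in I_0),\qquad\varepsilon_{kl}=1\ \text{ for all other pairs of opposite parity}.
\end{equation}

At all places other than the $v_i$ and $w_k$, let $\pi_v$ be the base point. At $w_k$ with $k\neq o$, each of the two prescribed summands is alone on its line. By (A6), the packet has two members whose signs differ exactly at $\alpha_k$ and $\alpha_o$. So the $\pi_{w_k}$ can be chosen to satisfy \eqref{mf}. Then $\pi=\otimes_v\pi_v$ occurs in the discrete spectrum. Suppose that it is not cuspidal.

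\medskip
{\bf Step 4: The exponents of $\pi$.}
Let $\xi_1\ab^{y_1}\otimes\cdots\otimes\xi_m\ab^{y_m}\otimes\pi_0$, with $m\geq1$, be any cuspidal datum occurring in a constant term of $\pi$, where the $\xi_q$ are unitary and the $y_q$ real. Then $\pi$ embeds in the corresponding induced representation. Compare the isobaric sums attached to $\pi$ and $\pi_0$, using \cite{JS81}. Each $\xi_q$ is some $\tau_k$. Since the $\tau_k$ are distinct, the numbers $\pm y_q$ belonging to one $\tau_k$ are pairwise distinct elements of $\frac{b_k-1}2+\BZ$. In particular $y_q\neq0$.

Suppose that $y=y_q$ is the first positive exponent belonging to $\tau_k$. The earlier ones belonging to $\tau_k$ are then at most $y-2$. At $w_k$, write the prescribed summand of $\phi_k$ as $\chi\otimes S_{c_k}$. The character $\chi\ab^{y+(c_k-1)/2}$ commutes with the cuspidal support of all earlier factors, and so can be moved to the front. By (A5), $y=-\frac{b_k-1}2$, which is absurd. Thus all $y_q$ are negative. Applying (A5) to the first factor in the same way, we get
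$$\xi_1\ab^{y_1}=\tau_i\ab^{-(b_i-1)/2}$$
for some $i$ with $b_i\geq2$. By \eqref{noemb}, $i\in I_0$.

Take the constant term along the maximal parabolic subgroup with Levi subgroup $\GL_{a_i}\times\Sp_{2n-2a_i}$, and project it to the part of type $\tau_i\ab^{y_1}$ on $\GL_{a_i}$. It is nonzero. Its cuspidal exponents on the second factor are among the $(y_2,\ldots,y_m)$ above, so it is square-integrable there (\cite[I.4.11]{MW95}). Hence
$$\pi\into\tau_i\ab^{-(b_i-1)/2}\rtimes\pi'$$
for an irreducible $\pi'$ in the discrete spectrum. The parameter of $\pi'$ is $\psi^i$.

\medskip
{\bf Step 5: The contradiction.}
Put $k=k(i)$ and $\gamma_v=\langle\alpha_k,\pi_v\rangle\langle\alpha_k,\pi'_v\rangle$. Lowering $b_i$ by two changes the parity of $\min(b_i,b_l)$ only when $b_l=b_i-1$. So \eqref{mf} for $\pi$ and $\pi'$, together with \eqref{root}, gives
$$\prod_v\gamma_v=\varepsilon_{i,j(i)}=-\delta_i.$$
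The places $v_{i'}$ contribute $\delta_i$. It remains to see that $\gamma_v=1$ elsewhere.

At a complex place, the symplectic parameter $\tau_{k,v}$ has the form $\xi\oplus\xi^\vee$. So $\alpha_k$ is trivial in both component groups.

At $w_l$, each summand coming from $\tau_k$ is alone on its line. It has position at most $2$ and even time $t$. By \cite[Theorem 1.3]{At22}, the integer in its extended segment is $\frac t2$ or $\frac t2-1$, and by (A6) the sign is $1$ or $-1$ respectively. In the first case, the tempered part of the Langlands data has no summand on this line. In the second, it has $\rho\otimes S_2$ with sign $-1$, or $\rho\otimes(S_1\oplus S_3)$ with alternating signs. So the sign is $-1$ exactly when the line occurs in the parameter of the symplectic part of the cuspidal support. That part is the same for $\pi_v$ and $\pi'_v$.

At any other finite place, $\pi_v$ is the base point. It is a subquotient of the standard module formed from $\tau_{i,v}\ab^{(b_i-1)/2}$ and the Langlands data of $\pi'_v$. Let $\phi$ be the parameter of that module. Then
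$$\|\phi_{\psi_v}\|=\|\phi_{\pi_v}\|\leq\|\phi\|\leq\|\phi_{\psi_v}\|.$$
The first inequality is strict unless $\pi_v$ is the Langlands quotient (\cite[XI.2.13]{BW00}). The second is Proposition \ref{lpar}(1) for $\pi'_v$. Hence $\pi_v$ is the Langlands quotient, and $\pi'_v$ is the base point of $\Pi_{\psi^i_v}$.

Thus $\prod_v\gamma_v=\delta_i$, a contradiction. So $\pi$ is cuspidal, and Theorem \ref{main} is proved. \qed

\subsection{Examples}
The field $F$ is totally imaginary throughout.

{\bf Example 1:} By induction on $b_i$, condition \eqref{gapcond} gives $b_i\leq a_i+2\sum_{b_j<b_i}a_j$. Multiplying by $a_i$ and summing gives $2n+1\leq(\sum_ia_i)^2$. This recovers \cite[Theorem 4.1]{JL16}.

{\bf Example 2:} For $\ul a=(1,2)$ and $b_2$ even, \cite[Section 4.2]{JL16} leaves open the cases $\ul b=(1,2),(1,4),(3,2),(5,2)$. By Corollary \ref{gap}, all four types are cuspidal. Likewise, the type of $(\tau,2m)\boxplus(1,1)$, with $\tau$ on $\GL_{2l}$, is cuspidal exactly when $m\leq l+1$.

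{\bf Example 3:} Let $\psi=(\tau,3)\boxplus(\omega_\tau,3)$, with $\tau$ orthogonal on $\GL_{2m}$, so that $2n=6m+2$. The Barbasch--Vogan dual of $[3^{2m+1}]$ is $[(2m+1)^2\,2m]$. It dominates the even partition $[(2m)^3\,2]$, whose multiplicities are at most $4$. Hence $2n=N^{(2)}_{\ul a,\ul b}$, the case in which \cite[Section 4.1]{JL16} expects a cuspidal member. But $R_2=0$ and $b_2>a_2$. So for every $m\geq1$ and every $\tau$, the packet has no cuspidal member.

{\bf Example 4:} Let $\ul b=(1,\ldots,1,b)$ with $b\geq2$. No swap is $\prec$ a flip of time $1$, so swaps can be ignored in computing $R_r$. An initial row has $e_x\neq e_{x+1}$ for odd $x$, and is otherwise arbitrary. Hence a pure flip at $(2k-1,1)$ requires flips at the positions $1,3,\ldots,2k-3$, and these suffice. The type is therefore cuspidal if and only if $b\leq a_r+2k$, where $k$ is the largest integer such that $1,3,\ldots,2k-1$ can be distributed among boxes of capacities $a_1,\ldots,a_{r-1}$. For $r=2$ the condition is
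$$b\leq a_2+2\lfloor\sqrt{a_1}\rfloor.$$
In particular, \eqref{gapcond} is not sufficient in general.

\end{document}
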